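\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\im}{\mathrm i}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Tr}{Tr}

\title{\textbf{Spontaneous Canted Order of the Heisenberg Antiferromagnet
in a Fixed Uniform Field}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the spin-$\frac12$ Heisenberg antiferromagnet on $\ZZ^d$, $d\ge2$, in a
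sufficiently weak uniform magnetic field has ground states with spontaneous staggered
magnetization perpendicular to the field. Equivalently, the lattice gas of pairs that
describes the strongly attractive Hubbard model condenses away from half filling.
The field destroys both reflection positivity and $\mathrm{SU}(2)$ symmetry.

Our main tool is a Gaussian lower-tail bound for the amplitude of inserting a particle
into the ground state. It follows from a Lee--Yang property of the wave function, and
it yields a moving-particle inequality whose cost is logarithmic in the distance.
Reflection positivity is used only at zero uniform field. For $d=2$ we also use the
recent computer-assisted proof of N\'eel order at zero field. For the Hubbard model we
obtain order in symmetry-breaking fields that vanish as $U\to\infty$; spontaneous order
at fixed finite $U$ is not proved.
\end{abstract}

\tableofcontents

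\section{Introduction and main results}

\subsection{Background and purpose}

At strong repulsion the half-filled Hubbard model is governed by the spin-$\frac12$
Heisenberg antiferromagnet. Miyao \cite{Miyao} made this relation quantitative, uniformly
in the volume. Using Lee--Yang theorems \cite{SF,RMZT}, he transferred Heisenberg N\'eel
order to the Hubbard model in staggered fields that vanish as $U\to\infty$.
Mishra and Senthilkumar \cite{MS} have since proved N\'eel order at fixed large $U$ in
all dimensions $d\ge2$. Both works start from order in the Heisenberg model. That order
rests on the infrared bounds of Dyson, Lieb and Simon \cite{DLS} and of Kennedy, Lieb and
Shastry \cite{KLS}, completed on the square lattice by Chadha et al.\ \cite{CWNSK}.

All these results concern zero uniform field. In a uniform field the N\'eel vector is
expected to turn perpendicular to the field, so that the spins cant and the remaining
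$\mathrm U(1)$ symmetry is broken. This is the spin-flop phase, also described as
Bose--Einstein condensation of magnons. The same question arises for superconductivity.
A particle--hole transformation of one spin species turns repulsion into attraction, the
uniform field into a chemical potential, and transverse N\'eel order into pair
condensation. Thus the antiferromagnet in a field is the reference model for the
attractive Hubbard model away from half filling.

For this reference model the classical method fails. Reflection positivity permits a
staggered longitudinal field, but not a uniform one, which is why the condensation
theorems of \cite{KLSXY,ALSSY} require half filling. The stability results of \cite{MS}
concern $\mathrm{SU}(2)$-invariant Hamiltonians. Nor is there a small parameter such as
low density or large spin. We know of no earlier proof of transverse order for this
model at any nonzero field.

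The purpose of this work is to prove such order for an interval of fields, in every
dimension $d\ge2$. We take from \cite{MS} the plan of using reflection positivity on
finitely many scales and an estimate for spin currents beyond them. The combination of
stable polynomials, a bootstrap, and flows routed around obstacles appears in the proof
of magnetization for the Heisenberg ferromagnet \cite{OAI}. The new ingredients here are
the concentration bound for insertion amplitudes (Proposition~\ref{prop:tail}) and the
moving-particle inequality derived from it (Proposition~\ref{prop:moving}). Neither uses
$\mathrm{SU}(2)$ invariance of the Hamiltonian.

\subsection{Heisenberg Hamiltonian in a uniform field}

Let $\Lambda=(\ZZ/L\ZZ)^d$ with $L\ge4$ even, and let $\mathcal B_\Lambda$ be its set of
nearest-neighbour bonds. We write $|x|$ for the $\ell^\infty$ distance from $x$ to the
origin and put $\eta_x=(-1)^{x_1+\dots+x_d}$. On $\bigotimes_{x\in\Lambda}\mathbb C^2$
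consider
\begin{equation}\label{eq:H}
 H_\Lambda(B,h)=\sum_{\{x,y\}\in\mathcal B_\Lambda}\boldsymbol S_x\cdot\boldsymbol S_y
 -B\sum_{x}S_x^{(3)}-h\sum_x\eta_xS_x^{(1)} .
\end{equation}
Here $B$ is the physical field. The auxiliary field $h$ breaks the symmetry under
rotations about the third axis and will be removed. Let $E_\Lambda(B,h)$ be the
ground-state energy. For $h>0$ the ground state is unique. We denote its expectation by
$\av{\cdot}$ and set
\[
 m_\Lambda(B,h)=\frac1{|\Lambda|}\sum_x\eta_x\av{S_x^{(1)}} .
\]

\subsection{Main theorems}

Put $m_2=0.04$, and $m_d=0.16$ for $d\ge3$.

\begin{thm}[Spontaneous transverse order]\label{thm:main}
Let $d\ge2$. There exist $B_0>0$ and $C<\infty$, depending only on $d$, with the
following property. For every $h\in(0,1]$ there is $L(h)<\infty$ such that, for all
$|B|\le B_0$ and all even $L\ge L(h)$,
\begin{equation}\label{eq:main}
 m_\Lambda(B,h)\ge m_d ,
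\end{equation}
and, for $\alpha=1,2,3$ and $x\in\Lambda$,
\begin{equation}\label{eq:main-cluster}
 \bigl|\av{S_0^{(\alpha)}S_x^{(\alpha)}}-\av{S_0^{(\alpha)}}\av{S_x^{(\alpha)}}\bigr|
 \le\frac{C}{\log^4(2+|x|)} .
\end{equation}
In particular,
$\displaystyle\lim_{h\downarrow0}\liminf_{L\to\infty}m_\Lambda(B,h)\ge m_d$
for every fixed $|B|\le B_0$.
\end{thm}

\begin{cor}[Canted ground states]\label{cor:canted}
Let $0\le B\le B_0$, and let $\omega_B$ be any limit point of $\av{\cdot}$ as
$L\to\infty$ and then $h\downarrow0$. This state minimizes the energy density at $h=0$,
and
\[
 \omega_B(\boldsymbol S_x)=(\eta_xm,\,0,\,\mu),\qquad
 m\ge m_d,\qquad \mu\ge\frac{m_d^2}{5d}\,B .
\]
Moreover, $\eta_x\,\omega_B(S_0^+S_x^-)\to m^2$ as $|x|\to\infty$.
\end{cor}

In the language of hard-core bosons, the last statement is off-diagonal long-range order
at density $\frac12+\mu$.

We also record the consequence for electrons. Let $H_\Lambda^{\rm Hub}$ be the
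nearest-neighbour Hubbard Hamiltonian with hopping $t\ne0$, repulsion $U$ and
$|\Lambda|$ electrons, as in \cite{Miyao}. Put $J=4t^2/U$.

\begin{cor}[Hubbard order in vanishing fields]\label{cor:Hubbard}
There are $U_0,C<\infty$, depending only on $d$ and $t$, such that for $U\ge U_0$,
$|B|\le B_0$, $h\in(0,1]$ and $L\ge L(h/2)$, every ground state of
\[
 H_\Lambda^{\rm Hub}-JB\sum_xS_x^{(3)}-Jh\sum_x\eta_xS_x^{(1)}
\]
has staggered magnetization density at least $m_d-C/(Uh)$.
\end{cor}

Under $c_{x\downarrow}\mapsto\eta_xc_{x\downarrow}^*$ this becomes a lower bound on the
pair amplitude of the attractive model, with chemical potential $JB/2$ measured from the
half-filling value. The three results are proved in Section~\ref{sec:assembly}.

\subsection{Scope of the results}

The constant $B_0$ is small and is not computed, whereas canted order is expected up to
the saturation field. We prove spontaneous magnetization, and make no claim about
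long-range order in the symmetric finite-volume ground states at $h=0$. The case $d=2$
depends on \cite{CWNSK}, in the form given in \cite[Corollary~1.3]{MS}, through
Lemma~\ref{lem:local} only.

Corollary~\ref{cor:Hubbard} falls short of superconductivity at fixed $U$. Our proof uses
a strictly positive wave function, and we have no substitute for it in the fermionic
problem.

\subsection{Strategy and outline}

Regard up spins as particles, and let $\psi(\sigma)>0$ be the ground-state amplitude of a
configuration $\sigma$. We study the spectral weight $N(T)$ of the transverse spin
$S_0^{(2)}$ at energies below about $1/T$. The proof shows that the bound
$N(T)\le(\log T)^{-4}$ improves itself, so that it persists as $h$ is lowered.

First, the bound implies decay of transverse correlations
(Section~\ref{sec:prelim}). Second, the generating polynomial of $\psi$ is stable.
Consequently, transverse correlations control the other correlations, and also the lower
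tails of the ratios $\psi(\sigma+x)/\psi(\sigma)$ (Section~\ref{sec:stable}). Third,
comparison with $B=0$ supplies local order and controls any bounded range of $T$
(Section~\ref{sec:reference}). Fourth, the blocks in which a particle is hard to insert
form only small clusters, so an added particle can be transported around them
(Section~\ref{sec:moving}). Finally, this transport estimate improves the bound on $N(T)$
for all large $T$ (Section~\ref{sec:assembly}).

\section{Ground-state representation and spectral weight}\label{sec:prelim}

Throughout, $|B|\le1$ and $0<h\le1$. Constants $C,c>0$ depend only on $d$ unless stated
otherwise, and may change from line to line.

\subsection{The positive ground state}

Rotate the odd sublattice by $\pi$ about the third axis. From now on we work in this
frame, where \eqref{eq:H} becomes
\begin{equation}\label{eq:Hrot}
 H=-\sum_{\{x,y\}\in\mathcal B_\Lambda}
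 \bigl(S_x^{(1)}S_y^{(1)}+S_x^{(2)}S_y^{(2)}-S_x^{(3)}S_y^{(3)}\bigr)
 -\sum_x\bigl(BS_x^{(3)}+hS_x^{(1)}\bigr).
\end{equation}
Vectors are functions of the set $\sigma\subset\Lambda$ of up spins. We write
$\sigma\pm x$ for adding or removing the site $x$, and $\sigma^e$ for exchanging the spins
on a bond $e$. Put
\[
 a_x=S_x^-,\qquad Y_x=a_x-a_x^*=-2\im S_x^{(2)} .
\]
Thus $(a_x\varphi)(\sigma)=\one_{x\notin\sigma}\,\varphi(\sigma+x)$, and $Y_x$ is a real
unitary matrix. For a real function $u$ let $a(u)=\sum_xu_xa_x$, and define $Y(u)$ and
$S^{(\alpha)}(u)$ likewise. Let $u_r$ be the uniform probability on
$\{0,\dots,r-1\}^d$.

By the Perron--Frobenius theorem, $H$ has a unique normalized ground state $\psi>0$. It
is translation invariant, and $m:=m_\Lambda(B,h)=\av{a_x}\le\frac12$. Set
$K=H-E_\Lambda(B,h)$. For real $\varphi=f\psi$, the eigenvalue equation gives
\begin{equation}\label{eq:Dirichlet}
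\begin{aligned}
 \cE(\varphi):=\ip{\varphi}{K\varphi}
 ={}&\frac14\sum_{e}\sum_\sigma\psi(\sigma)\psi(\sigma^e)
      \bigl(f(\sigma^e)-f(\sigma)\bigr)^2\\
 &+\frac h2\sum_x\sum_{\sigma\not\ni x}\psi(\sigma)\psi(\sigma+x)
      \bigl(f(\sigma+x)-f(\sigma)\bigr)^2 .
\end{aligned}
\end{equation}
Writing the energy as a double commutator, we also have
\begin{equation}\label{eq:fsum}
 \cE(Y(u)\psi)\le C\sum_xu_x^2 .
\end{equation}

\subsection{Transverse spectral weight}

Define
\[
 G(x)=\ip{Y_0\psi}{Y_x\psi}=4\av{S_0^{(2)}S_x^{(2)}},\qquad
 \cV(u)=\sum_{x,y}u_xu_yG(x-y).
\]
Let $\nu$ be the spectral probability measure of $K$ in the vector $Y_0\psi$. For
$T\ge1$ put
\[
 \varphi_T=e^{-T^2K^2}Y_0\psi,\qquad
 N(T)=\ip{\varphi_T}{Y_0\psi}=\int e^{-T^2s^2}\,d\nu(s).
\]
The vector $\varphi_T$ is real, $\|\varphi_T\|\le1$, and $\cE(\varphi_T)\le1/T$. With
$O(t)=e^{\im tH}Oe^{-\im tH}$ and $g_T(t)=(4\pi T^2)^{-1/2}e^{-t^2/4T^2}$, we have
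\begin{equation}\label{eq:OT}
 \varphi_T=O_T\psi,\qquad O_T=\int g_T(t)\,Y_0(t)\,dt,\qquad \|O_T\|\le1 .
\end{equation}
We use the Lieb--Robinson bound \cite{LR,HK} in the following form. For operators
$O_x,O_y$ of norm at most one at distinct sites,
\begin{equation}\label{eq:LR}
 \|[O_x(t),O_y]\|\le C|t|\,e^{C|t|-|x-y|}.
\end{equation}

\begin{lem}[Elementary bounds]\label{lem:elementary}
For $T\ge1$ and $x\ne0$,
\begin{align}
 N(T)&\le(hT)^{-1/2},\label{eq:Ward}\\
 |G(x)|&\le N(|x|^{1/2})+Ce^{-c|x|}.\label{eq:GN}
\end{align}
\end{lem}

\begin{proof}
Write $\varphi_T=f\psi$. Then
$N(T)=\sum_{\sigma\not\ni0}\psi(\sigma)\psi(\sigma+0)\,(f(\sigma)-f(\sigma+0))$.
By Cauchy--Schwarz and \eqref{eq:Dirichlet},
$N(T)^2\le2m\,\cE(\varphi_T)/h\le1/(hT)$.

For \eqref{eq:GN} we use the Gaussian filter of Hastings and Koma \cite{HK}. Let $\nu_x$
be the real spectral measure of $K$ between $Y_0\psi$ and $Y_x\psi$. Its total mass is
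$G(x)$, and $\av{[Y_0(t),Y_x]}=2\im\int\sin(ts)\,d\nu_x(s)$. Take $T=|x|^{1/2}$ in
\[
 \operatorname{erf}(Ts)=\frac2\pi\int_0^\infty e^{-t^2/4T^2}\,\frac{\sin ts}{t}\,dt .
\]
Apply \eqref{eq:LR} for $t\le c|x|$, and bound the commutator by $2$ otherwise. This gives
$|\int\operatorname{erf}(Ts)\,d\nu_x|\le Ce^{-c|x|}$. For $s\ge0$ we have
$0\le1-\operatorname{erf}(Ts)\le e^{-T^2s^2}$. By Cauchy--Schwarz and translation
invariance, the rest of $G(x)$ is therefore at most $N(T)$ in absolute value.
\end{proof}

\subsection{Random paths}

The following standard construction is where $d\ge2$ first enters.

\begin{lem}[Paths with logarithmic overlap]\label{lem:paths}
Let $n\ge2$ and $x,y\in\ZZ^d$ with $|x-y|\le n$. There is a random self-avoiding
nearest-neighbour path $\gamma$ from $x$ to $y$ in $\{z:|z-x|\le n\}$ such that
$\theta_z=\operatorname{Prob}(z\in\gamma)$ satisfies $\sum_z\theta_z^2\le C\log n$.
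\end{lem}

\begin{proof}
Choose $v$ uniformly in this cube. Follow the segments from $x$ to $v$ and from $v$ to
$y$ within bounded distance, and erase loops. Comparing the volume of a cone with that of
the cube gives $\theta_z\le C(1+|z-x|)^{1-d}+C(1+|z-y|)^{1-d}$.
\end{proof}

\section{Stable polynomials and insertion amplitudes}\label{sec:stable}

In this section we show that $G$ controls the fluctuations of the wave function itself.
Let $\PP(\sigma)=\psi(\sigma)^2$, with expectation $\EE$. Define the insertion amplitudes
\[
 \rho_x(\sigma)=\frac{(a_x\psi)(\sigma)}{\psi(\sigma)},\qquad
 \rho(u)=\sum_xu_x\rho_x .
\]
Then $\rho_x\ge0$, $\EE\rho_x=m$ and $\EE\rho_x^2\le1$.

\subsection{Stability of the ground state}

A polynomial is \emph{stable} if it does not vanish when all its variables have positive
imaginary part. We need four known facts.
\begin{itemize}
\item[(S1)] Products, locally uniform limits, differentiation, identification of
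variables, positive rescaling, and setting a variable to a real value take stable
polynomials to stable polynomials or to zero \cite{Wagner}.
\item[(S2)] A linear operator $\mathcal T$ on multiaffine polynomials in $z$ has the same
property if its symbol $\mathcal T\bigl[\prod_i(z_i+w_i)\bigr]$ is stable in $(z,w)$
\cite{BB09}.
\item[(S3)] A real stable multiaffine polynomial satisfies
$P\,\partial_i\partial_jP\le\partial_iP\,\partial_jP$ at real points \cite{Wagner}.
\item[(S4)] A real stable polynomial in two variables has the form
$\pm\det(A_0+sA_1+tA_2)$, with real symmetric matrices and $A_1,A_2\ge0$. This is the
Helton--Vinnikov theorem in the form of \cite{BB10}.
\end{itemize}
For a vector $\varphi$ put $P_\varphi(z)=\sum_\sigma\varphi(\sigma)\prod_{x\in\sigma}z_x$.
The next lemma is a form of the Suzuki--Fisher theorem \cite{SF}. Its proof follows the
treatment of the exclusion process in \cite{BBL}.

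\begin{lem}[Lee--Yang property]\label{lem:stable}
\begin{itemize}
\item[\rm(i)] Real one-site operators with positive determinant preserve stability, and
$P_\psi$ is stable.
\item[\rm(ii)] If $\varphi$ is real and $P_\varphi$ is stable, then so is
\[
 F_\varphi(s,t)=\sum_\sigma\Bigl(\prod_x(1+s_xa_x)\varphi\Bigr)(\sigma)\,
 \Bigl(\prod_x(1-t_xa_x)\varphi\Bigr)(\sigma).
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) The operator $1\mapsto\alpha+\gamma z$, $z\mapsto\beta+\delta z$ has symbol
$\beta+\delta z+w(\alpha+\gamma z)$. This is stable if $\alpha\delta>\beta\gamma$, because
$z\mapsto(\beta+\delta z)/(\alpha+\gamma z)$ then preserves the upper half-plane. In
particular, the exponential of a one-site term of $-H$ preserves stability.

Up to an additive constant, a bond term of $-H$ is the projection $\Pi$ onto the symmetric
state with one up spin. We have $e^{\varepsilon\Pi}=1+2\kappa\Pi$ with $\kappa>0$. Its
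symbol is $Q=(z_1+w_1)(z_2+w_2)+\kappa(z_1+z_2)(w_1+w_2)$, and
\[
 4Q=(1+\kappa)(z_1+z_2+w_1+w_2)^2-(z_1+w_1-z_2-w_2)^2-\kappa(z_1+z_2-w_1-w_2)^2 .
\]
This form has only one positive square and is positive on the open positive orthant.
Hence $\lambda\mapsto Q(\xi+\lambda v)$ has only real zeros for real $\xi$ and positive
$v$, so $Q$ is stable. By Trotter's formula, $e^{-\tau K}$ preserves stability. Apply it
to the vector with polynomial $1$ and let $\tau\to\infty$.

(ii) Since $a_x$ acts as $\partial_{z_x}$,
\[
 F_\varphi(s,t)=\prod_x(1-\partial_{z_x}\partial_{z'_x})
 \bigl[P_\varphi(z+s)\,P_\varphi(-z'-t)\bigr]\Big|_{z=z'=0}.
\]
The bracket is multiaffine, and it is stable because $P_\varphi$ is real. The symbol
$(z+w)(z'+w')-1$ of $1-\partial_z\partial_{z'}$ is stable. Finally,
$F_\varphi(0,0)=\|\varphi\|^2\ne0$.
\end{proof}

\subsection{Correlation inequalities}

Part (ii) below is an equal-time counterpart of \cite[Lemma~2.3]{MS}.

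\begin{lem}[Monotonicity and domination]\label{lem:domination}
\begin{itemize}
\item[\rm(i)] Each $\rho_x(\sigma)$ is nonincreasing in $\sigma$.
\item[\rm(ii)] For $\alpha=1,2,3$ and all $x,y$,
\[
 \bigl|\av{S_x^{(\alpha)}S_y^{(\alpha)}}-\av{S_x^{(\alpha)}}\av{S_y^{(\alpha)}}\bigr|
 \le\tfrac14G(x-y).
\]
In particular, $G\ge0$ and $\|(a(u_r)-m)\psi\|^2\le\cV(u_r)$.
\end{itemize}
\end{lem}

\begin{proof}
For distinct $x,y\notin\sigma$, apply (S3) to $\partial^\sigma P_\psi$ at the origin. This
gives $\psi(\sigma)\psi(\sigma+x+y)\le\psi(\sigma+x)\psi(\sigma+y)$. Since $\rho_x$
vanishes when $x$ is occupied, (i) follows.

Let $x\ne y$ and $\varphi=e^{\theta Y_x+\theta'Y_y}\psi$. By Lemma~\ref{lem:stable} and
(S3), $\ip{\varphi}{a_xa_y\varphi}\le\ip{\varphi}{a_x\varphi}\ip{\varphi}{a_y\varphi}$.
As $\varphi$ is real, this says that in the state $\varphi$ the covariance of $S_x^{(1)}$
and $S_y^{(1)}$ is at most the expectation of $S_x^{(2)}S_y^{(2)}$. The two rotations fix
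$S^{(2)}$, and independently take $S^{(1)}$ to any of $\pm S^{(1)},\pm S^{(3)}$. This
proves the inequality for $x\ne y$. For $x=y$ it holds because $G(0)=1$. The last claim
follows from $a_x=S_x^{(1)}-\im S_x^{(2)}$.
\end{proof}

\subsection{Gaussian lower tails}

\begin{prop}[Concentration of insertion amplitudes]\label{prop:tail}
For every nonzero $u\ge0$, with $|u|_1=\sum_xu_x$,
\begin{equation}\label{eq:tail}
 \PP\Bigl(\rho(u)\le\frac m2|u|_1\Bigr)
 \le\exp\Bigl(-\frac{m^2|u|_1^2}{8\cV(u)}\Bigr).
\end{equation}
\end{prop}

\begin{proof}
Put $\Phi_\sigma(s)=(e^{sa(u)}\psi)(\sigma)/\psi(\sigma)$ and
\[
 p(s,t)=F_\psi(su,tu)=\EE\bigl[\Phi_\sigma(s)\Phi_\sigma(-t)\bigr].
\]

\emph{Step 1: an upper bound on $p$.}
We use Knese's two-variable Sz\'asz inequality \cite{Knese}, and include its proof. The
polynomial $p$ is real stable with $p(0,0)=1$. In (S4) put $D=(A_1+A_2)^{1/2}$ and
$X=DA_0^{-1}D$. Write $A_i=DA_i'D$, where $A_i'\ge0$ and $A_1'+A_2'$ is the projection
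onto the range of $D$. The matrices $A_1',A_2'$ commute, so
\[
 p(s,t)=\det(1+XM),\qquad M=sA_1'+tA_2',\qquad\|M\|\le\max(|s|,|t|).
\]
Apply $|1+\zeta|\le e^{\operatorname{Re}\zeta+|\zeta|^2/2}$ to the eigenvalues of $XM$.
Their squared moduli sum to at most $\|M\|^2\Tr X^2$, whence
\[
 |p(s,t)|\le\exp\bigl(\operatorname{Re}\Tr XM+\tfrac12\|M\|^2\Tr X^2\bigr).
\]
The linear term of $p$ gives $\Tr XM=m|u|_1(s-t)$. The quadratic term of $p(s,s)$ gives
\[
 \Tr X^2=2\|a(u)\psi\|^2-2\av{a(u)^2}
 =\sum_{x\ne y}u_xu_yG(x-y)+2\sum_xu_x^2\|a_x\psi\|^2\le2\cV(u).
\]
Taking $t=-\bar s$, we obtain for every complex $s$
\begin{equation}\label{eq:Szasz}
 \EE|\Phi_\sigma(s)|^2\le\exp\bigl(2m|u|_1\operatorname{Re}s+|s|^2\cV(u)\bigr).
\end{equation}

\emph{Step 2: a pointwise lower bound.}
The polynomial $\Phi_\sigma(s)=(\partial^\sigma P_\psi)(su)/\psi(\sigma)$ is stable and
has nonnegative coefficients. Hence $\Phi_\sigma(s)=\prod_i(1+\alpha_is)$ with
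$\alpha_i\ge0$ and $\sum_i\alpha_i=\rho(u)$. For $s=\lambda(-1+\im)$ with $\lambda>0$,
\[
 |1+\alpha_is|^2=1-2\lambda\alpha_i+2\lambda^2\alpha_i^2\ge e^{-2\lambda\alpha_i}.
\]
Thus \eqref{eq:Szasz} yields
$\EE\,e^{2\lambda(m|u|_1-\rho(u))}\le e^{2\lambda^2\cV(u)}$. Markov's inequality with
$\lambda=m|u|_1/(4\cV(u))$ proves \eqref{eq:tail}.
\end{proof}

\section{Comparison with zero uniform field}\label{sec:reference}

Here we collect what is needed from the reflection-positive model. Let $H_0$ be
\eqref{eq:Hrot} at $B=0$, and let $\Delta$ be the lattice Laplacian. Gaussian domination
\cite{DLS,KLS} states that, for real $w$ with $\sum_xw_x=0$,
\begin{equation}\label{eq:GD}
 H_0-E_\Lambda(0,h)\ge S^{(2)}(w)-\tfrac12\ip{w}{(-\Delta)^{-1}w}.
\end{equation}
This holds for every $h\ge0$. Indeed, the proof uses a basis in which $S^{(1)}$, $S^{(2)}$
and $\im S^{(3)}$ are real, and there the field term is real and reflection symmetric.

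\subsection{Spectral weight on a bounded range of scales}

\begin{prop}[Initial estimate]\label{prop:initial}
There is $C_*<\infty$, depending only on $d$, such that for every $T_1\ge4$ there is
$B(T_1)>0$ with
\[
 N(T)\le N(T_1)+C_*T^{-1/3},\qquad 4\le T\le T_1,
\]
whenever $|B|\le B(T_1)$, $0<h\le1$ and $L\ge100T_1$.
\end{prop}

\begin{proof}
Fix $T\in[2,T_1]$. Put $u=u_{\lceil T\rceil}$, $w=\delta_0-u$, and
\[
 \chi=TKe^{-T^2K^2}Y_0\psi=P\psi,\qquad P=T\int g_T'(t)\,\im Y_0(t)\,dt=P^*.
\]
Then $\cE(\chi)\le1/T$. Lemma~\ref{lem:paths} and Thomson's principle give
$\ip{w}{(-\Delta)^{-1}w}\le C\log T$.

Let $P^z$ and $w^z$ be the translates by $z$, and let $(\xi_z)$ be independent uniform
signs. Evaluate \eqref{eq:GD}, with the function $\lambda\sum_z\xi_zw^z$, in the vector
$\exp(\im\varepsilon\sum_z\xi_zP^z)\psi$. The left side is at most $K+|B||\Lambda|$ as an
operator. Expand the expectation of $K$ to second order in $\varepsilon$, and that of the
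source to first order. By the Lieb--Robinson bound, $P$ is a sum of local operators whose
norms decay exponentially in their radius. Hence the nested commutators in the Taylor
remainders have norm at most $C_{T_1}|\Lambda|$. Averaging over the signs and dividing by
$|\Lambda|$, we find
\[
 \lambda\varepsilon\ip{\chi}{Y(w)\psi}
 \le\varepsilon^2\cE(\chi)+C\lambda^2\log T+|B|
 +C_{T_1}(\varepsilon^3+\lambda\varepsilon^2).
\]
Take $\lambda=\varepsilon T^{-1/2}$. Choose $\varepsilon$ small in terms of $T_1$, and
then set $B(T_1)=\varepsilon^2/T_1$. The result is
$\ip{\chi}{Y(w)\psi}\le CT^{-1/2}\log T$.

By Cauchy--Schwarz and \eqref{eq:fsum},
$|\ip{\chi}{Y(u)\psi}|\le(T\,\cE(Y(u)\psi))^{1/2}\le CT^{-1/2}$. Adding the two bounds,
\[
 \int Ts\,e^{-T^2s^2}d\nu(s)=\ip{\chi}{Y_0\psi}\le CT^{-1/3}.
\]
Since $2y^2e^{-y^2}\le Cye^{-y^2/4}$ for $y\ge0$, this estimate at $T/2$ gives
$-N'(T)\le CT^{-4/3}$ on $[4,T_1]$. Integration completes the proof.
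\end{proof}

\subsection{Local N\'eel order}

In the rotated frame, the mean square of the N\'eel vector averaged over a cube is
\[
 q(r)=\av{S^{(1)}(u_r)^2}+\av{S^{(2)}(u_r)^2}+\av{S^{(3)}(\eta u_r)^2}.
\]
For even $r$, translation invariance gives $\av{S^{(3)}(\eta u_r)}=0$. Hence
Lemma~\ref{lem:domination} implies
\begin{equation}\label{eq:qm}
 m^2\ge q(r)-\tfrac34\cV(u_r).
\end{equation}

\begin{lem}[Order on a fixed scale]\label{lem:local}
For each $r$ there is $\varepsilon(r)\in(0,1)$ such that $q(r)\ge m_d^2+\frac1{2000}$
whenever $|B|$, $h$ and $1/L$ are at most $\varepsilon(r)$.
\end{lem}

The proof is given in Appendix~\ref{app:local}.

\subsection{The bootstrap hypothesis}

Fix $T_0\ge4$, depending only on $d$, so that
\begin{equation}\label{eq:T0}
 T^{-1/4}+C_*T^{-1/3}\le\tfrac14(\log T)^{-4}\qquad(T\ge T_0).
\end{equation}
The hypothesis to be propagated is
\begin{equation}\tag{H}\label{H}
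 N(T)\le(\log T)^{-4}\quad\text{for all }T\ge T_0 .
\end{equation}
By \eqref{eq:GN} and $0\le G\le1$, it implies
\begin{equation}\label{eq:Gdecay}
 0\le G(x)\le C\log^{-4}(2+|x|).
\end{equation}
Consequently, for cubes $Q,Q'$ of side $r\le L/20$ at distance at least $l\ge0$,
\begin{equation}\label{eq:blockG}
 r^{-2d}\sum_{x\in Q,\,y\in Q'}G(x-y)\le C\log^{-4}(2+r+l).
\end{equation}
Indeed, pairs at distance less than $\sqrt r$ occur only if $l<\sqrt r$, and they form a
fraction at most $C/r$ of all pairs.

\section{A moving-particle inequality}\label{sec:moving}

In this section we bound the spin current between distant sites by the energy
\eqref{eq:Dirichlet}. Short moves are treated by a crude estimate. Long moves pass through
blocks in which the insertion amplitude is large.

\subsection{Local exchanges}

Let $\ell\ge2$, and let $Q$ be a cube of side at most $\ell$. Define
\[
 Z_Q(\sigma)=\max_\pi\frac{\psi(\sigma)}{\psi(\pi\sigma)}\ge1,
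\]
where $\pi$ runs over products of at most $\ell$ nearest-neighbour transpositions in $Q$.

\begin{lem}[Cost of local exchanges]\label{lem:exchange}
We have $\EE Z_Q^4\le\ell^{C\ell}$.
\end{lem}

\begin{proof}
Fix an integer $j\ge0$. Let $Q_i$ be the set of sites within distance $i$ of $Q$, and put
$\tau=(\ell+2j)^{-d}$, so that $\tau|Q_j|\le1$.

\emph{Step 1: a path expansion.}
Let $V$ be the diagonal part of $K$. The Dyson series for
$\psi(\sigma)=(e^{-\tau K}\psi)(\sigma)$ is a sum over paths $(\sigma_t)_{0\le t\le\tau}$
starting at $\sigma$, integrated over the times of their moves. A move either exchanges
unequal neighbouring spins, with weight $\frac12$, or flips one spin, with weight $h/2$.
Each path has the further weight $\psi(\sigma_\tau)\exp(-\int_0^\tau V(\sigma_t)dt)$.
Multiplying by $\psi(\sigma_0)$ defines a probability measure $\mathbf P$ on paths, under
which $\sigma_0$ has law $\PP$.

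Let $\mathsf n$ count the moves that involve a site of $Q_j$. The corresponding terms of
$H$ sum to an operator of norm at most $(d+1)|Q_j|$. The mean of $\binom{\mathsf n}{k}$ is
the time-ordered integral of $k$ insertions of this operator between contractions
$e^{-tK}$. Therefore
\[
 \mathbf P(\mathsf n>j)\le\frac{(d+1)^{j+1}}{(j+1)!}.
\]

\emph{Step 2: modification of paths.}
Suppose that $\mathbf P(\mathsf n\le j\mid\sigma_0=\sigma)\ge\frac12$. Let $\mathcal P_i$
be the set of paths with no move across the edge boundary of $Q_i$ and at most $j$ moves
inside $Q_i$. The edge boundaries of $Q_0,\dots,Q_j$ are disjoint. Hence
$\mathbf P(\mathcal P_i\mid\sigma_0=\sigma)\ge1/(2j+2)$ for some $i\le j$.

Fix the history outside $Q_i$ and the ordered list of the $n\le j$ moves inside. Given
$\pi$, precede this list by a fixed list of $\ell'\le\ell$ exchanges that lead from
$\pi\sigma$ to $\sigma$. Then choose all the inner times anew. This produces paths from
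$\pi\sigma$ with the same final configuration, and distinct original data produce distinct
paths. The volume of inner times changes from $\tau^n/n!$ to $\tau^{n+\ell'}/(n+\ell')!$.
The integral of $V$ changes by at most $C\tau|Q_j|\le C$. Thus
\[
 \frac{\psi(\pi\sigma)}{\psi(\sigma)}
 \ge\frac{e^{-C}}{2j+2}\Bigl(\frac{\tau}{2(j+\ell)}\Bigr)^{\ell}\ge(\ell+j)^{-C\ell}.
\]

By Markov's inequality, the two steps give
$\PP\bigl(Z_Q>(\ell+j)^{C\ell}\bigr)\le2(d+1)^{j+1}/(j+1)!$. Summation over $j$, using
$y^k\le k!\,e^y$, proves the lemma.
\end{proof}

\subsection{Clusters of bad blocks}

For the rest of this section assume \eqref{H} and $m\ge m_d$. Let $r\le L/20$ be an integer
exceeding a sufficiently large constant $r_1=r_1(d)$.

For $b\in\ZZ^d$, the \emph{block} $b$ is the image in $\Lambda$ of
$rb+\{0,\dots,r-1\}^d$. It is \emph{bad} for $\sigma$ if the average of $\rho_x(\sigma)$
over it is at most $m/2$, and \emph{good} otherwise. Two indices are $*$-adjacent if their
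$\ell^\infty$ distance is one. For bad $b$, let $\rad(b)$ be the supremum of $|b'-b|$ over
the $*$-connected bad cluster of $b$. For good $b$, put $\rad(b)=-1$. By
Lemma~\ref{lem:domination}(i), $\rad(b)$ is nondecreasing in $\sigma$.

The next proof uses the binary-tree argument familiar from level-set percolation
\cite{RS}.

\begin{lem}[Bad clusters are small]\label{lem:clusters}
For integers $0\le n\le L/(20r)$,
\[
 \PP(\rad(b)\ge n)\le p_n:=\exp\bigl(-c\,(\log r)^2\log^{3/2}(n+2)\bigr).
\]
\end{lem}

\begin{proof}
Put $n_0=0$ and $n_i=\lceil100^{(3/2)^{i-1}}\rceil$ for $i\ge1$. Then
$n_1+\dots+n_{i-1}\le n_i/4$. If $\rad(b)\ge n_i$, there is $b'$ with $|b'-b|=n_i$ such
that both $\rad(b)$ and $\rad(b')$ are at least $n_{i-1}$. Iterating, we obtain a binary
tree with $2^i$ leaves, all of which are bad. Leaves that separate at level $k$ are at
index distance at least $n_k/2$, so their blocks are at distance at least $rn_k/4$. When
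$rn_i\le L/20$, these distances are the same on the torus. The number of possible trees is
at most
\[
 \prod_{k=1}^i(3n_k)^{d2^{i-k}}\le e^{C2^i}.
\]

For a fixed tree, let $u$ be the sum of the uniform probabilities on its leaves. Then
$|u|_1=2^i$, and \eqref{eq:blockG} gives
\[
 \cV(u)\le C2^i\sum_{k=0}^i\frac{2^k}{(\log r+(3/2)^k)^4}
 \le\frac{C2^i}{(\log r)^2}\sum_{k\ge0}\Bigl(\frac89\Bigr)^k .
\]
By Proposition~\ref{prop:tail}, all its leaves are bad with probability at most
$\exp(-c2^i(\log r)^2)$. For $r\ge r_1$ this absorbs the number of trees. Finally, take
the largest $i$ with $n_i\le n$. Then $\log(n+2)\le C(3/2)^i$, so
$2^i\ge c\log^{3/2}(n+2)$.
\end{proof}

Increasing $r_1$ if necessary, we have
\begin{equation}\label{eq:psum}
 \sum_{n\ge0}(n+2)^dp_n^{1/4}\le e^{-c(\log r)^2}.
\end{equation}

\subsection{Transport over long distances}

\begin{prop}[Moving-particle inequality]\label{prop:moving}
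Assume \eqref{H} and $m\ge m_d$. Let $r_1\le r\le R\le L/100$ and $|x-y|\le R$. Then, for
every real $\varphi$,
\begin{equation}\label{eq:moving}
 \bigl|\ip{a_x\varphi}{a_y\psi}-\ip{a_x\psi}{a_y\varphi}\bigr|
 \le r^{Cr}\sqrt{\cE(\varphi)\log R}+Ce^{-c(\log r)^2}\|\varphi\|.
\end{equation}
\end{prop}

\begin{proof}
Write $\varphi=f\psi$. The expression to be estimated is
\begin{equation}\label{eq:current}
 \sum_{\sigma\not\ni x,y}\psi(\sigma)^2\rho_x(\sigma)\rho_y(\sigma)
 \bigl(f(\sigma+x)-f(\sigma+y)\bigr).
\end{equation}
Lift $x,y$ to $\ZZ^d$, and let $b_x,b_y$ be their blocks. Put $n=\lceil R/r\rceil+1$ and
$\Gamma=\{b:|b-b_x|\le n\}$. All indices below lie within distance $2n$ of $b_x$.

Let $Q_b$ be the cube of side $3r$ concentric with the block $b$, and take $\ell=6dr$. For
a good block, let $z_b$ be a site of it at which $\rho_z(\sigma)$ is maximal. Then
$z_b\notin\sigma$ and $\psi(\sigma+z_b)>\frac m2\psi(\sigma)$. Set
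$Z_b(\sigma)=Z_{Q_b}(\sigma+z_b)$ for good $b$, and $Z_b=0$ for bad $b$. Summing over the
possible positions of $z_b$ and applying Lemma~\ref{lem:exchange}, we get
\begin{equation}\label{eq:Zb}
 \EE Z_b^4\le4m^{-2}r^d\,\EE Z_{Q_b}^4\le r^{Cr}.
\end{equation}

\emph{Step 1: the exceptional configurations.}
Let $\mathcal X$ be the event that $\rad(b)\ge\min(|b-b_x|,|b-b_y|)$ for some
$b\in\Gamma$. By \eqref{eq:psum}, $\PP(\mathcal X)\le Ce^{-c(\log r)^2}$. The event is
increasing, so
\begin{equation}\label{eq:sizebias}
 \EE[\rho_x^2\one_{\mathcal X}]
 =\sum_{\sigma\in\mathcal X,\ \sigma\not\ni x}\psi(\sigma+x)^2\le\PP(\mathcal X).
\end{equation}

We also need to truncate $\rho_x$ and $\rho_y$. If $b_x$ is good, $x\notin\sigma$ and
$\rho_x<1/A$, then $Z_{b_x}>mA/2$. By \eqref{eq:Zb},
\[
 \PP(x\notin\sigma,\ \rho_x<1/A)\le p_0+r^{Cr}A^{-4}.
\]
The function $\sigma\mapsto\psi(\Lambda\setminus\sigma)$ is the ground state for $(-B,h)$,
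and it has the same $m$ and $N$. The preceding bound for that ground state reads
\[
 \EE[\rho_x^2\one_{\rho_x>A}]
 =\PP\bigl(x\in\sigma,\ \psi(\sigma-x)<\psi(\sigma)/A\bigr)\le p_0+r^{Cr}A^{-4}.
\]
Take $A=r^{C'r}$ with $C'$ large, and put
$\mathcal X'=\mathcal X\cup\{\rho_x>A^2\}\cup\{\rho_y>A^2\}$. Since
$\PP(\rho_y>A^2)\le A^{-4}$, \eqref{eq:sizebias} gives
\[
 \EE[\rho_x^2\one_{\mathcal X'}]
 \le\PP(\mathcal X)+\EE[\rho_x^2\one_{\rho_x>A}]+A^{-2}\le Ce^{-c(\log r)^2}.
\]
The same holds for $\rho_y$. The summand in \eqref{eq:current} is bounded by
$\psi(\sigma)\bigl(\rho_y|\varphi(\sigma+x)|+\rho_x|\varphi(\sigma+y)|\bigr)$. By
Cauchy--Schwarz, the contribution of $\mathcal X'$ is therefore at most the last term of
\eqref{eq:moving}.

\emph{Step 2: moves near a good block.}
For each pair $z,z'\in Q_b$, fix a representation of the transposition $(z\,z')$ as a
product of at most $\ell$ nearest-neighbour transpositions in $Q_b$. If
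$z,z'\notin\sigma$, this gives a sequence
$\sigma+z=\sigma_0,\sigma_1,\dots,\sigma_k=\sigma+z'$. Define
\[
 e_b(\sigma)=\sum_{z,z'\in Q_b\setminus\sigma}\ \sum_{i<k}
 \psi(\sigma_i)\psi(\sigma_{i+1})\bigl(f(\sigma_{i+1})-f(\sigma_i)\bigr)^2 .
\]
For fixed $z,z',i$, the map $\sigma\mapsto\sigma_i$ is injective. The cubes $Q_b$ have
bounded overlap. Hence \eqref{eq:Dirichlet} gives
\begin{equation}\label{eq:eb}
 \sum_\sigma\sum_be_b(\sigma)\le r^C\cE(\varphi).
\end{equation}
For good $b$ let $\delta_b=\max_{z\in Q_b\setminus\sigma}|f(\sigma+z)-f(\sigma+z_b)|$, and
let $\delta_b=0$ for bad $b$. Along a sequence starting at $\sigma+z_b$, we have
$\psi(\sigma_i)\ge m\psi(\sigma)/(2Z_b)$. Consequently,
\begin{equation}\label{eq:delta}
 \psi(\sigma)\,\delta_b\le\frac{2Z_b}{m}\sqrt{\ell\,e_b(\sigma)}.
\end{equation}

\emph{Step 3: detours around bad clusters.}
Fix $\sigma\notin\mathcal X$ with $x,y\notin\sigma$. Then $b_x$ and $b_y$ are good. A bad
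cluster $\mathcal C$ that meets $\Gamma$ lies in a cube of radius less than $n$ which
contains neither of them. So $b_x$ and $b_y$ belong to the infinite nearest-neighbour
component of $\ZZ^d\setminus\mathcal C$. Let $\partial\mathcal C$ be the set of points of
this component that are $*$-adjacent to $\mathcal C$. It consists of good blocks. For a
finite $*$-connected set, this boundary is connected by nearest-neighbour steps
\cite{Kesten,Timar}.

Take the random path $\gamma\subset\Gamma$ from $b_x$ to $b_y$ given by
Lemma~\ref{lem:paths}. Let $\mathcal C$ be the first bad cluster that it meets. The points
just before its first visit and just after its last visit to $\mathcal C$ lie in
$\partial\mathcal C$. Join them within $\partial\mathcal C$, and continue in this way.
After erasing loops, we have a path $\gamma'$ of good blocks from $b_x$ to $b_y$.
Telescoping through the configurations $\sigma+z_b$ gives
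\[
 |f(\sigma+x)-f(\sigma+y)|\le2\sum_{b\in\gamma'}\delta_b .
\]
If $b\in\gamma'\setminus\gamma$, there is $b'\in\gamma$ with $1\le|b-b'|\le n$ and
$\rad(b')\ge|b-b'|-1$. Averaging over $\gamma$, we obtain
\begin{equation}\label{eq:Theta}
 |f(\sigma+x)-f(\sigma+y)|\le2\sum_b\Theta_b\delta_b,\qquad
 \Theta_b=\theta_b+\sum_{1\le|b-b'|\le n}\theta_{b'}\one_{\rad(b')\ge|b-b'|-1}.
\end{equation}
Minkowski's inequality and Lemma~\ref{lem:clusters} give
$(\EE\Theta_b^4)^{1/4}\le\theta_b+\sum_{b'\ne b}\theta_{b'}\,p_{|b-b'|-1}^{1/4}$. By
Young's convolution inequality and \eqref{eq:psum},
\begin{equation}\label{eq:Thetasum}
 \sum_b(\EE\Theta_b^4)^{1/2}\le C\sum_b\theta_b^2\le C\log R .
\end{equation}

\emph{Step 4: summation.}
Outside $\mathcal X'$ we have $\rho_x\rho_y\le A^4$. By \eqref{eq:delta},
\eqref{eq:Theta} and Cauchy--Schwarz, the remaining part of \eqref{eq:current} is at most
\[
 CA^4\sqrt\ell\,\Bigl(\sum_b\EE[\Theta_b^2Z_b^2]\Bigr)^{1/2}
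 \Bigl(\sum_\sigma\sum_be_b(\sigma)\Bigr)^{1/2}
\]
in absolute value. By \eqref{eq:Zb}, \eqref{eq:eb} and \eqref{eq:Thetasum}, this is at
most $r^{Cr}\sqrt{\cE(\varphi)\log R}$.
\end{proof}

\section{Closing the bootstrap and proof assembly}\label{sec:assembly}

\subsection{Improvement at low energies}

Since distance costs only a logarithm, we can move a particle much farther than the length
$T$ associated with the energy $1/T$. At such distances, even the weak decay
\eqref{eq:Gdecay} gives a power of $T$.

\begin{prop}[Improved spectral bound]\label{prop:improve}
There is $T_*$, depending only on $d$, such that \eqref{H} and $m\ge m_d$ imply
\[
 N(T)\le\tfrac14(\log T)^{-4}
 \qquad\text{whenever } T\ge T_*\text{ and }L\ge100\lceil e^{\sqrt T}\rceil .
\]
\end{prop}

\begin{proof}
Take $R=\lceil e^{\sqrt T}\rceil$ and $r=\lceil\sqrt{\log T}\rceil$. Put $\bar a=a(u_R)$
and $\varphi=\varphi_T$. Since $N(T)=\ip{a_0\psi}{\varphi}-\ip{a_0\varphi}{\psi}$,
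\[
 mN(T)=\bigl[\ip{a_0\psi}{\bar a\varphi}-\ip{a_0\varphi}{\bar a\psi}\bigr]
 +\ip{a_0\varphi}{(\bar a-m)\psi}-\ip{a_0\psi}{(\bar a-m)\varphi}.
\]
We have $r^{Cr}=T^{o(1)}$ and $\cE(\varphi)\log R\le CT^{-1/2}$. Averaging
\eqref{eq:moving} over $y$ therefore bounds the bracket by
$T^{-1/4+o(1)}+Ce^{-c(\log\log T)^2}$.

Lemma~\ref{lem:domination} and \eqref{eq:blockG} give
$\|(\bar a-m)\psi\|\le C(\log R)^{-2}\le C/T$. By \eqref{eq:LR},
$\sum_y\|[a_y,Y_0(t)]\|\le C(1+|t|)^d$. Hence, by \eqref{eq:OT},
\[
 \|(\bar a-m)\varphi\|\le\|(\bar a-m)\psi\|+\|[\bar a,O_T]\|\le C/T+C(T/R)^d .
\]
All these bounds are $o((\log T)^{-4})$, with rates that depend only on $d$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: choice of constants.}
By \eqref{eq:blockG}, there is an even $r_0=r_0(d)$ such that \eqref{H} implies
$\cV(u_{r_0})\le\frac1{2000}$ when $L\ge20r_0$. Set, in this order,
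\[
 h_0=\varepsilon(r_0),\qquad T_1=\max(T_0,T_*,h_0^{-2}),\qquad B_0=\min(h_0,B(T_1)).
\]
These constants depend only on $d$. Fix $|B|\le B_0$, an arbitrary $h_*\in(0,h_0]$, and
\[
 L\ge100\max\bigl(r_0,\,T_1,\,\lceil e^{1/h_*}\rceil\bigr).
\]
By \eqref{eq:qm} and Lemma~\ref{lem:local},
\begin{equation}\label{eq:Hm}
 \text{\eqref{H} and }h\le h_0\quad\Longrightarrow\quad m\ge m_d .
\end{equation}

\emph{Step 2: self-improvement.}
For $h\in[h_*,1]$ let $F(h)=\sup_{T\ge T_0}(\log T)^4N(T)$. We claim that $F(h)\le1$,
which is \eqref{H}, implies $F(h)\le\frac12$.

Consider first $T\ge T_1$. If $T\ge h^{-2}$, then \eqref{eq:Ward} and \eqref{eq:T0} give
$N(T)\le T^{-1/4}\le\frac14(\log T)^{-4}$. If $T<h^{-2}$, then $h<h_0$ and
$\sqrt T<1/h_*$. So the same bound follows from \eqref{eq:Hm} and
Proposition~\ref{prop:improve}. For $T_0\le T\le T_1$, Proposition~\ref{prop:initial} and
\eqref{eq:T0} now give
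\[
 N(T)\le\tfrac14(\log T_1)^{-4}+C_*T^{-1/3}\le\tfrac12(\log T)^{-4}.
\]

\emph{Step 3: continuity.}
The ground state is nondegenerate, so $N(T)$ is jointly continuous in $(h,T)$. By
\eqref{eq:Ward}, $(\log T)^4N(T)\to0$ as $T\to\infty$, uniformly for $h\in[h_*,1]$. Thus
$F$ is continuous. Also $F(1)\le\frac14$, by \eqref{eq:Ward} and \eqref{eq:T0}. Since $F$
takes no value in $(\frac12,1]$, hypothesis \eqref{H} holds on all of $[h_*,1]$.

By \eqref{eq:Hm}, $m_\Lambda(B,h_*)\ge m_d$. The energy is concave in $h$, so $m_\Lambda$
is nondecreasing in $h$. As $h_*$ was arbitrary, this proves \eqref{eq:main}.
Lemma~\ref{lem:domination} and \eqref{eq:Gdecay} give \eqref{eq:main-cluster}.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:canted}]
Let $e(B)$ be the limiting ground-state energy density at $h=0$. The auxiliary field has
norm $h|\Lambda|/2$, so $\omega_B$ attains $e(B)$. Everything except the bound on $\mu$
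now follows from Theorem~\ref{thm:main}, together with the reality and translation
invariance of $\psi$.

At $B=0$, spin-flip symmetry gives $\omega_0(S_x^{(3)})=0$. In the frame
\eqref{eq:Hrot}, rotate every spin of $\omega_0$ about the second axis by an angle
$\alpha\in[0,1]$ towards the third axis. The exchange energy density is minimal at
$\alpha=0$, and its second derivative is at most $2d$. Hence
\[
 e(B)\le e(0)+d\alpha^2-Bm_d\sin\alpha .
\]
The choice $\alpha=Bm_d/(2d)$ gives $e(B)\le e(0)-m_d^2B^2/(5d)$. Using $\omega_B$ as a
trial state at zero field gives $e(B)\ge e(0)-B\mu$. The bound on $\mu$ follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Hubbard}]
Let $D_\Lambda$ count the doubly occupied sites. At zero field,
\cite[Proposition~3.1]{Miyao} provides a unitary $W$ such that, in operator norm,
\[
 WH_\Lambda^{\rm Hub}W^*=UD_\Lambda+T^{(0)}_\Lambda+H^{(2)}_\Lambda+O(|\Lambda|U^{-2}).
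\]
The generators of $W$ have range at most two and interaction norm $O(U^{-1})$. Hence
conjugation by $W$ changes our two field terms by $O(|\Lambda|U^{-2})$.

Those terms conserve the local particle and doublon numbers, as do the terms of
$T^{(0)}+H^{(2)}$ \cite[Lemma~3.2]{Miyao}. For such an interaction of bounded norm and
large $U$, \cite[Lemma~4.2]{Miyao} with $\beta\to\infty$ shows that the lowest energy is
attained in the sector $D_\Lambda=0$. By \cite[Proposition~5.2]{Miyao}, the operator in
this sector is $J(H_\Lambda(B,h)-d|\Lambda|/4)$. The Hubbard ground-state energy is thus
\[
 E^{\rm Hub}(h)=J\bigl(E_\Lambda(B,h)-d|\Lambda|/4\bigr)+O(|\Lambda|U^{-2}).
\]
Let $m^{\rm Hub}$ be the staggered magnetization density of a ground state at $h$. Two
applications of the variational principle give
\[
 \tfrac12Jh|\Lambda|\,m^{\rm Hub}\ge E^{\rm Hub}(h/2)-E^{\rm Hub}(h)
 \ge\tfrac12Jh|\Lambda|\,m_\Lambda(B,h/2)-C|\Lambda|U^{-2}.
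\]
Now apply \eqref{eq:main}.
\end{proof}

\appendix

\section{Proof of the local-order lemma}\label{app:local}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Take any sequence with $B,h\to0$ and $L\to\infty$. It suffices to show that
$\liminf q(r)>m_d^2+\frac1{2000}$. In this appendix, $H_0$ denotes the Hamiltonian at
$B=h=0$.

In the original frame, average the ground states over translations and spin rotations. This
does not change $q(r)$, and the averaged states $\omega_L$ satisfy
$\omega_L(H_0)-E_\Lambda(0,0)=o(|\Lambda|)$. Any subsequential limit $\omega$ minimizes
the energy density of $H_0$, and it is invariant under spin rotations and lattice
symmetries. In the rotated frame, let $\varrho$ be the measure on $[-\pi,\pi)^d$ with
Fourier coefficients $\omega(S_0^{(2)}S_x^{(2)})$. Along the subsequence,
\[
 q(r)\longrightarrow3\int|\hat u_r|^2\,d\varrho\ge3\varrho(\{0\}).
\]

For $d=2$, \cite[Corollary~1.3]{MS}, which rests on \cite{CWNSK}, states that this N\'eel
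weight is at least $0.00076$ for every symmetrized translation-invariant minimizer. This
suffices, since $3\cdot0.00076>0.04^2+\frac1{2000}$.

For $d\ge3$ we extend the argument of \cite{KLS} from exact ground states to the states
$\omega_L$.

\emph{Step 1: the infrared bound.}
Let $g$ be real and finitely supported. Put $w=-\Delta g$ and $X_z=S^{(2)}(w^z)$; these
operators commute. For $\xi\in\{\pm1\}^\Lambda$ define
\[
 M_\xi=\prod_z\frac{\cos\varepsilon X_z+\xi_z\sin\varepsilon X_z}{\sqrt2},\qquad
 M_\xi^2=\prod_z\frac{1+\xi_z\sin2\varepsilon X_z}{2}.
\]
The map $O\mapsto\sum_\xi M_\xi OM_\xi$ is the average of the conjugations by
$\exp(\im\varepsilon\sum_z\xi_zX_z)$ over uniform signs. Apply $\omega_L(M_\xi\cdot M_\xi)$
to \eqref{eq:GD} with the function $\lambda\varepsilon\sum_z\xi_zw^z$, where $\lambda>0$.
Sum over $\xi$ and divide by $|\Lambda|$. Since $\ip{g^z}{-\Delta g^{z'}}$ vanishes for
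distant $z,z'$, we obtain, with an $O(\varepsilon^3)$ term uniform in $L$,
\[
 2\lambda\varepsilon^2\omega_L(X_0^2)
 \le\frac{\varepsilon^2}{2}\,\omega_L([X_0,[H_0,X_0]])
 +\frac{\lambda^2\varepsilon^2}{2}\ip{g}{-\Delta g}+O(\varepsilon^3)+o(1).
\]
Let $L\to\infty$, divide by $\varepsilon^2$, and let $\varepsilon\to0$.

Put $\kappa(k)=d^{-1}\sum_i\cos k_i$ and $\beta=\int\kappa\,d\varrho$. The energy per bond
is $-3\beta$, so comparison with the classical N\'eel state gives $\beta\ge\frac1{12}$.
The double commutator has expectation $2\beta\sum_{\{x,y\}}(w_x+w_y)^2$. The functions
$|\hat g|^2$ approximate every even nonnegative continuous function uniformly. Hence, away
from $k=0$, the measure $\varrho$ has a density with respect to normalized Lebesgue
measure, bounded by
\[
 \inf_{\lambda>0}\Bigl(\frac{\beta d(1+\kappa)}{\lambda}
 +\frac{\lambda}{8d(1-\kappa)}\Bigr)
 =\sqrt{\frac\beta2}\sqrt{\frac{1+\kappa}{1-\kappa}} .
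\]

\emph{Step 2: the sum rule.}
It follows that
\[
 \beta\le\varrho(\{0\})+\sqrt{\beta/2}\;I_d,\qquad
 I_d=\int\kappa_+\sqrt{\frac{1+\kappa}{1-\kappa}}\,\frac{dk}{(2\pi)^d}.
\]
The integrand is a convex function of $\kappa$, and $\kappa$ is the average of its
three-coordinate versions. Jensen's inequality therefore gives $I_d\le I_3$, as in
\cite{KLSXY}. The integral $I_3\approx0.350$ is evaluated in \cite{KLS,BU}. From
$I_3<0.36$ and $\beta\ge\frac1{12}$ we get $\varrho(\{0\})>0.009$. Finally,
$3\cdot0.009>0.16^2+\frac1{2000}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALSSY} M.~Aizenman, E.~H. Lieb, R.~Seiringer, J.~P. Solovej and J.~Yngvason,
Bose--Einstein quantum phase transition in an optical lattice model,
\emph{Phys. Rev. A} 70 (2004), 023612.

\bibitem{BU} J.~E. Bj\"ornberg and D.~Ueltschi, Reflection positivity and infrared bounds
for quantum spin systems, in \emph{The Physics and Mathematics of Elliott Lieb}, Vol.~1,
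EMS Press, 2022, 77--108.

\bibitem{BB09} J.~Borcea and P.~Br\"and\'en, The Lee--Yang and P\'olya--Schur programs. I,
\emph{Invent. Math.} 177 (2009), 541--569.

\bibitem{BB10} J.~Borcea and P.~Br\"and\'en, Multivariate P\'olya--Schur classification
problems in the Weyl algebra, \emph{Proc. London Math. Soc.} 101 (2010), 73--104.

\bibitem{BBL} J.~Borcea, P.~Br\"and\'en and T.~M. Liggett, Negative dependence and the
geometry of polynomials, \emph{J. Amer. Math. Soc.} 22 (2009), 521--567.

\bibitem{CWNSK} N.~Chadha, T.~Wang, P.~A. Nosov, M.~G. Scheer and E.~Khalaf, Establishing
N\'eel order in the square-lattice antiferromagnetic Heisenberg model: a bootstrap proof,
arXiv:2611.03241.

\bibitem{DLS} F.~J. Dyson, E.~H. Lieb and B.~Simon, Phase transitions in quantum spin
systems with isotropic and nonisotropic interactions, \emph{J. Stat. Phys.} 18 (1978),
335--383.

\bibitem{HK} M.~B. Hastings and T.~Koma, Spectral gap and exponential decay of
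correlations, \emph{Commun. Math. Phys.} 265 (2006), 781--804.

\bibitem{KLS} T.~Kennedy, E.~H. Lieb and B.~S. Shastry, Existence of N\'eel order in some
spin-$\frac12$ Heisenberg antiferromagnets, \emph{J. Stat. Phys.} 53 (1988), 1019--1030.

\bibitem{KLSXY} T.~Kennedy, E.~H. Lieb and B.~S. Shastry, The XY model has long-range
order for all spins and all dimensions greater than one, \emph{Phys. Rev. Lett.} 61
(1988), 2582--2584.

\bibitem{Kesten} H.~Kesten, Aspects of first passage percolation, in \emph{Lecture Notes
in Math.} 1180, Springer, 1986, 125--264.

\bibitem{Knese} G.~Knese, Global bounds on stable polynomials, \emph{Complex Anal. Oper.
Theory} 13 (2019), 1895--1915.

\bibitem{LR} E.~H. Lieb and D.~W. Robinson, The finite group velocity of quantum spin
systems, \emph{Commun. Math. Phys.} 28 (1972), 251--257.

\bibitem{MS} A.~Mishra and A.~Senthilkumar, N\'eel order at strong coupling in the
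half-filled Hubbard model, arXiv:2612.23527.

\bibitem{Miyao} T.~Miyao, Hubbard--Heisenberg thermodynamic comparison at half filling in
a fixed staggered field, arXiv:2605.30663.

\bibitem{OAI} OpenAI, Spontaneous magnetization in the quantum Heisenberg ferromagnet,
preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{RMZT} C.~Rayudu, T.~Misawa, A.~Zhao and J.~Takahashi, Lee--Yang theorem for
fermions, arXiv:2609.23942.

\bibitem{RS} P.-F. Rodriguez and A.-S. Sznitman, Phase transition and level-set
percolation for the Gaussian free field, \emph{Commun. Math. Phys.} 320 (2013), 571--601.

\bibitem{SF} M.~Suzuki and M.~E. Fisher, Zeros of the partition function for the
Heisenberg, ferroelectric, and general Ising models, \emph{J. Math. Phys.} 12 (1971),
235--246.

\bibitem{Timar} \'A.~Tim\'ar, Boundary-connectivity via graph theory, \emph{Proc. Amer.
Math. Soc.} 141 (2013), 475--480.

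\bibitem{Wagner} D.~G. Wagner, Multivariate stable polynomials: theory and applications,
\emph{Bull. Amer. Math. Soc.} 48 (2011), 53--84.

\end{thebibliography}

\end{document}
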